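\documentclass{amsart}
\usepackage{amsmath, amssymb}

\def\acl{\operatorname{acl}}
\def\dcl{\operatorname{dcl}}
\def\tp{\operatorname{tp}}
\def\trdeg{\operatorname{trdeg}}
\def\GL{\operatorname{GL}}
\def\dcf{\operatorname{DCF}_0}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\C{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Minimality of geodesic flows]{Fibrations and the minimality of\\ algebraic geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $v$ be the Reeb vector field of an algebraic contact form on a compact real algebraic manifold.
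It is shown that if the nondegenerate closed orbits of $v$ are Zariski dense, then the generic type of $v$ in the theory of differentially closed fields is minimal and disintegrated.
In particular this holds for the geodesic flow of every compact real algebraic Riemannian manifold of negative curvature.
This settles a problem arising from work of Jaoui, who proved orthogonality to the constants in all dimensions and disintegration for surfaces.
The theorem also applies to rank one manifolds of nonpositive curvature, to every algebraic metric on a surface of negative Euler characteristic, and to generic algebraic metrics of high degree on any compact algebraic manifold of dimension at least two.
The proof combines the Moosa--Pillay description of types without proper fibrations with a semialgebraic averaging argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
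A vector field $v$ on an irreducible complex algebraic variety $X$ determines a finite rank type $p$ over $\CC$ in $\dcf$, its {\em generic type}, which is realised by every Zariski dense integral curve.
Two basic properties that $p$ may have can be expressed in terms of these curves.
The type is {\em minimal} if:
\begin{itemize}
\item[(1)]
For any Zariski dense integral curve $\gamma$ and any differential field $L\supseteq\CC$, the transcendence degree of $L(\gamma)$ over $L$ is $0$ or $\dim X$.
\end{itemize}
A minimal $p$ is {\em disintegrated}, or geometrically trivial, if:
\begin{itemize}
\item[(2)]
Any Zariski dense integral curves $\gamma_1,\dots,\gamma_r$, no two of which are interalgebraic over $\CC$, generate a field of transcendence degree $r\dim X$ over $\CC$.
\end{itemize}
When $\dim X\geq 2$, property~(1) is a strong form of irreducibility in the sense of Painlev\'e and Umemura.
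It implies that $\gamma$ cannot be obtained by successively solving linear equations, substituting into abelian functions, and solving arbitrary equations of order less than $\dim X$.

Consider a compact real algebraic Riemannian manifold of dimension $n\geq 2$, for instance a compact nonsingular algebraic submanifold of Euclidean space.
Its unit speed geodesics are the integral curves of an algebraic vector field on a variety of dimension $2n-1$.
In negative curvature this is the standard example of a chaotic flow, and its model theory was taken up by Jaoui in~\cite{jaoui1,jaoui2,jaoui3}.
He proved that the generic type is orthogonal to the constants for every~$n$.
For $n=2$, and more generally for mixing Anosov flows on threefolds, he showed that there are no proper rational factors and deduced disintegration.
The problem left by this work is whether, in negative curvature, {\em the generic type is minimal and disintegrated in every dimension.}
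For $n\geq 3$ I know of no result beyond orthogonality to the constants.
The known proofs of minimality for generic equations use either a zero of the vector field~\cite{jaoui4,jaoui5} or differentially transcendental coefficients~\cite{df}, and a geodesic flow has neither.

We answer the question affirmatively, and under a much weaker hypothesis than negative curvature.
The main result is Theorem~\ref{main}:
\begin{itemize}
\item[(3)]
If the nondegenerate closed orbits of an algebraic Reeb flow on a compact manifold are Zariski dense, then~(1) and~(2) hold.
\end{itemize}
In Section~\ref{geodesic-section} we apply this to negative curvature, to rank one nonpositive curvature, and to all surfaces that have positive topological entropy or no degenerate closed geodesic (Theorem~\ref{geodesic}).
In Section~\ref{generic-section} we deduce that~(1) and~(2) hold for a generic algebraic metric of high degree on {\em any} compact algebraic manifold of dimension at least two (Theorem~\ref{generic}).

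The strategy comes from Moosa and Pillay~\cite{mp}.
Minimality concerns all extensions of the base field, and these cannot be seen in the real dynamics.
But it is shown in~\cite{mp} that a type with no proper fibrations, a condition that involves no new parameters, is either almost internal to a non locally modular minimal type or is a power of a minimal type up to interalgebraicity.
That this applies to real flows is an idea of Jaoui~\cite{jaoui3}.
In Section~\ref{nofibre-section} we observe that each alternative other than minimality produces a second vector field commuting with $v$.
In Section~\ref{orbit-section} such fields are excluded by Poincar\'e's classical argument with periodic orbits (see~\cite{kozlov}).

The new step is the exclusion of fibrations in arbitrary dimension, in Section~\ref{reeb-section}.
If $X\dashrightarrow Y$ is a fibration then the contact form immerses its fibres in the cotangent spaces of $Y$, and the flow acts linearly from one fibre to another.
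Since the Liouville measure is finite, the linear symmetries of a fibre form a compact group.
Since that measure is algebraic, averaging the contact form over these groups is a semialgebraic operation.
The outcome is either a first integral or a second invariant $1$-form, and the closed orbits allow neither.

Our results concern the generic type.
We do not classify the invariant subvarieties of $X$, nor the interalgebraic pairs in~(2).

\section{No real fibrations}
\label{nofibre-section}

\noindent
We work in a sufficiently saturated model of $\dcf$ whose field of constants $\C$ contains $\CC$.
See~\cite{pillay96} for the stability theory used.
Following~\cite{mp}, a stationary type $\tp(a/A)$ has {\em no proper fibrations} if every $c\in\dcl(Aa)$ satisfies $c\in\acl(A)$ or $a\in\acl(Ac)$.
A type $\tp(a/\CC)$ is {\em finite dimensional} if the differential field $\CC\langle a\rangle$ has finite transcendence degree over $\CC$.

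\begin{fact}
\label{facts}
Let $q=\tp(a/\CC)$ be finite dimensional and nonalgebraic.
\begin{itemize}
\item[(a)]
If $q$ has no proper fibrations, then either $q$ is almost internal to $\C$, or $a$ is interalgebraic over $\CC$ with a tuple of independent realisations of a locally modular minimal type over $\CC$.
\item[(b)]
If $q$ is almost internal to $\C$ and $\acl(\CC a)\cap\C=\CC$, then $q$ is interalgebraic with the generic type of a translation invariant vector field on a connected commutative algebraic group over $\CC$.
\item[(c)]
If $q$ is minimal and locally modular then it is disintegrated.
\end{itemize}
\end{fact}

Part~(a) is Proposition~2.3 of~\cite{mp}, specialised to $\dcf$ as in \S5 of that paper.
Part~(c) is a consequence of the Hrushovski--Sokolovi\'c classification of nontrivial locally modular types; see~\cite{hi,fjm}.
Part~(b) follows from Kolchin's Galois theory~\cite{kolchin}; see also~\cite{jm}.
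Indeed, $a$ is interalgebraic with a tuple from a strongly normal extension of $\CC$.
Such an extension is the function field of a connected algebraic group $G$, with an invariant vector field as derivation.
As there are no new constants, the corresponding one-parameter subgroup is Zariski dense.
So $G$ is commutative, and the intermediate differential fields are the function fields of its quotients.

For the rest of the paper $X$ is a smooth geometrically irreducible variety over $\RR$, and $v$ is a nonzero regular vector field on $X$.
We write $E$ for the algebraic closure of $\CC(X)$, and view $v$ as a derivation of $E$.
The generic type of $v$ is $p=\tp(a/\CC)$, where $a$ is the generic point of $X$ in the differential field $(\CC(X),v)$.
By an {\em algebraic} function, vector field or $1$-form we mean an element of $E$, $\operatorname{Der}(E/\CC)$ or $\Omega_{E/\CC}$, respectively.
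These may be multivalued on $X$.
They are {\em invariant} if their Lie derivative along $v$ vanishes.

\begin{proposition}
\label{criterion}
Suppose that $\dim X\geq 2$ and that
\begin{itemize}
\item[(i)]
every differential subfield of $\RR(X)$ containing $\RR$ has transcendence degree $0$ or $\dim X$ over $\RR$, and
\item[(ii)]
every invariant algebraic vector field lies in $\CC v$.
\end{itemize}
Then $p$ is minimal and disintegrated.
\end{proposition}

\begin{proof}
If $h\in E$ and $v(h)=0$ then $hv$ is invariant.
So by~(ii) the constant field of $E$ is $\CC$.

Choose a differential subfield $F=\CC\langle c\rangle$ of $\CC(X)$ of least positive transcendence degree over $\CC$.
Then $\tp(c/\CC)$ has no proper fibrations.
Complex conjugation is an automorphism of the differential field $\CC(X)$, so $c$ and $\bar c$ fall under the same alternative of Fact~\ref{facts}(a).
The compositum $F\overline F$ is stable under conjugation, and is therefore the complexification of a differential subfield of $\RR(X)$.
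By~(i), $a$ and $(c,\bar c)$ are interalgebraic over $\CC$.

In the first alternative $p$ is almost internal to $\C$.
By Fact~\ref{facts}(b), $E$ is then algebraic over the function field of a commutative algebraic group on which $v$ is translation invariant.
The Lie algebra of this group consists of invariant algebraic vector fields and has dimension $\dim X\geq 2$, contradicting~(ii).

So $a$ is interalgebraic over $\CC$ with a tuple $(e_1,\dots,e_\ell)$ in which each $\tp(e_i/\CC)$ is minimal and locally modular.
Passing to a maximal independent subtuple, we may assume that the fields $\CC\langle e_i\rangle$ are algebraically independent over $\CC$.
There is then a derivation $w$ of $E$ that agrees with $v$ on $\CC\langle e_1\rangle$ and vanishes on $\CC\langle e_i\rangle$ for $i>1$.
It commutes with $v$ on each of these fields, and hence on $E$.
As $v$ is nonzero on each of them, (ii) forces $\ell=1$.
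Thus $p$ is minimal and locally modular, and Fact~\ref{facts}(c) applies.
\end{proof}

\section{Closed orbits}
\label{orbit-section}

\noindent
We now fix the geometric setting.

\begin{definition}
A {\em compact algebraic Reeb flow} is a triple $(X,\alpha,N)$ in which $\dim X=2n-1\geq 3$, $\alpha$ is a regular $1$-form over $\RR$ with $\alpha\wedge(d\alpha)^{n-1}$ nowhere zero, and $N$ is a compact connected component of $X(\RR)$.
Its vector field $v$ is defined by $\alpha(v)=1$ and $\iota_vd\alpha=0$.
\end{definition}

Write $\phi_t$ for the flow of $v$ on $N$.
It preserves $\alpha$, the splitting $TN=\RR v\oplus\ker\alpha$, and the finite measure $\mu=|\alpha\wedge(d\alpha)^{n-1}|$.
A closed orbit of period $T$ through $x\in N$ is {\em nondegenerate} if no eigenvalue of $d\phi_T$ on $\ker\alpha_x$ is a root of unity.
Hyperbolic closed orbits are nondegenerate.
The hypothesis we are interested in is:
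\begin{itemize}
\item[$(*)$]
The union of the nondegenerate closed orbits in $N$ is Zariski dense in $X$.
\end{itemize}
As $X$ is smooth, every nonempty open subset of $N$ is Zariski dense.
So $(*)$ holds if these orbits are dense in some such subset.

\begin{lemma}
\label{rigid}
Assume $(*)$.
\begin{itemize}
\item[(a)]
The invariant algebraic functions, $1$-forms and vector fields are the elements of $\CC$, $\CC\alpha$ and $\CC v$, respectively.
\item[(b)]
If $D$ is a rational distribution on $X$ with $[v,D]\subseteq D$ and $v\notin D$, then $D\subseteq\ker\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
(a)
Let $\beta$ be an invariant algebraic $1$-form.
It is regular on an irreducible finite \'etale cover of some nonempty Zariski open $U\subseteq X_\CC$.
Let $\Gamma$ be the Zariski closure of its graph in $T^*X_\CC$.
For $x\in U$ the fibre $\Gamma_x$ is the finite set of values of $\beta$ at $x$.
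The canonical lift of $v$ to $T^*X$ is regular and tangent to $\Gamma$, so its flow preserves $\Gamma$.

Suppose $x\in U$ lies on a nondegenerate closed orbit of period $T$.
Then $d\phi_T$ permutes $\Gamma_x$, so some power of it fixes $\Gamma_x$ pointwise.
By nondegeneracy $\Gamma_x\subseteq\CC\alpha_x$.
Such points $x$ are Zariski dense, and so $\beta\in E\alpha$.

If $h$ is an invariant algebraic function, this applies to $\beta=dh$.
Since $dh(v)=0$ and $\alpha(v)=1$, we get $dh=0$ and $h\in\CC$.
For general $\beta$ we have $\beta=\beta(v)\alpha$, and $\beta(v)$ is an invariant function, so $\beta\in\CC\alpha$.
Finally let $w$ be an invariant algebraic vector field.
Then $\iota_wd\alpha$ is an invariant $1$-form that kills $v$, so it is zero.
Hence $w=\alpha(w)v$, where $\alpha(w)$ is invariant and so constant.

(b)
The closure of the graph of $D$ in the Grassmann bundle of $TX$ is likewise preserved by the flow.
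So at a point $x$ of a nondegenerate closed orbit where $D$ is defined and $v(x)\notin D_x$, the subspace $D_x$ is stable under $d\phi_T$.
It is the sum of its intersections with the generalised eigenspaces.
The one for the eigenvalue $1$ is $\CC v(x)$, and the others lie in $\ker\alpha_x$.
Thus $D_x\subseteq\ker\alpha_x$ for a Zariski dense set of $x$.
\end{proof}

In dimension three the hypothesis simplifies.

\begin{lemma}
\label{three}
If $\dim X=3$ and there are infinitely many nondegenerate closed orbits, then $(*)$ holds.
\end{lemma}

\begin{proof}
An algebraic curve contains only finitely many closed orbits.
So if $(*)$ fails, infinitely many nondegenerate closed orbits lie on an irreducible surface $Z$.
They are Zariski dense in $Z$, which is therefore defined over $\RR$ and tangent to $v$.
By Seidenberg's theorem~\cite{seidenberg}, $v$ lifts to a regular vector field on the normalisation $Z'$ of $Z$, and the lift has no zeros.
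The singular locus of $Z'$ is finite and invariant, hence empty.
So the real points of $Z'$ over $N$ form a closed analytic surface with a nowhere zero analytic vector field.
All but finitely many of our orbits lift to closed orbits on it whose multiplier is not $\pm1$.

This is impossible, by the following classical argument.
Passing to a component and to a double cover, we may assume that the surface is a torus.
No closed orbit bounds a disc, so cutting along one leaves an annulus containing the others.
Their accumulation set is compact and invariant, so by the Poincar\'e--Bendixson theorem it contains a closed orbit.
The return map of that orbit is analytic with a nonisolated fixed point, so it is the identity.
The nearby orbits then have multiplier~$1$.
\end{proof}

\section{Fibrations of Reeb flows}
\label{reeb-section}

\noindent
Reeb fields do in general have fibrations.
If $u$ is a nowhere zero vector field on a variety $Y$, then the tautological form on $\{\zeta\in T^*Y:\zeta(u)=1\}$ is a contact form whose Reeb field projects to $u$.
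Lemma~\ref{rigid}(b) says that under $(*)$ every fibration maps to one of this kind.
We use the finiteness of $\mu$ to rule that out.

\begin{proposition}
\label{nofibrations}
Let $(X,\alpha,N)$ be a compact algebraic Reeb flow satisfying $(*)$.
Then every differential subfield of $\RR(X)$ containing $\RR$ has transcendence degree $0$ or $\dim X$ over $\RR$.
\end{proposition}

\begin{proof}
Suppose $F$ is such a subfield, of transcendence degree $m>0$, and that $d:=\dim X-m>0$.
Choose a smooth affine real variety $Y$ with function field $F$, on which $u:=v|_F$ is regular and which has \'etale coordinates $y_1,\dots,y_m$.
These identify each real cotangent space of $Y$ with $\RR^m$.
Choose a nonempty Zariski open $U\subseteq X$ on which $F\subseteq\RR(X)$ induces a smooth morphism $\pi:U\to Y$.
Put $N^\circ=N\cap U$, and $N_y=N^\circ\cap\pi^{-1}(y)$ for $y\in Y(\RR)$.

The distribution $D=\ker d\pi$ satisfies $[v,D]\subseteq D$.
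By Lemma~\ref{rigid}(a) we have $u\neq0$, so $v\notin D$.
By Lemma~\ref{rigid}(b) we can therefore write
$$\alpha=b_1\,dy_1+\dots+b_m\,dy_m$$
with $b=(b_1,\dots,b_m)$ regular on $U$.
For $w\in D_x$ we have $\iota_wd\alpha=\sum_i w(b_i)\,dy_i$.
As $d\alpha$ is nondegenerate on $\ker\alpha\supseteq D$, it follows that
\begin{equation}
\label{immersion}
b:N_y\to T_y^*Y(\RR)=\RR^m\quad\text{is an immersion.}
\end{equation}

Let $\mu_y$ be the positive density on $N_y$ obtained by dividing $\mu$ by $|dy_1\wedge\dots\wedge dy_m|$, and let $\nu_y=b_*\mu_y$.
By Fubini's theorem $\nu_y$ is finite for almost every $y$.
Let $W_y\subseteq\RR^m$ be the linear span of $b(N_y)$, which is also the span of the support of $\nu_y$.
Call a linear isomorphism $g:W_y\to W_{y'}$ {\em admissible} if $g_*\nu_y=c\,\nu_{y'}$ for some real $c>0$.
Admissible maps are closed under composition and inversion.
Let $K_y\leq\GL(W_y)$ be the group of admissible automorphisms of $W_y$.

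\begin{claim}
\label{definable}
Admissibility is a semialgebraic condition on $(y,y',g)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{definable}]
The fibres of~\eqref{immersion} are discrete and belong to a semialgebraic family, so they are finite of bounded size.
For $\zeta\in\RR^m$ and $w=(w_1,\dots,w_d)\in(\RR^m)^d$, set
$$\rho_y(\zeta,w)=\sum_x\mu_y\big(db_x^{-1}w_1,\dots,db_x^{-1}w_d\big),$$
where $db_x$ is the differential of~\eqref{immersion}, and the sum is over those $x\in N_y$ such that $b(x)=\zeta$ and the image of $db_x$ contains all the $w_i$.
This is a semialgebraic function of $(y,\zeta,w)$.
Away from a semialgebraic set of dimension less than $d$, which is $\nu_y$-null, $b(N_y)$ is a $d$-dimensional manifold on which $\nu_y$ has density $\rho_y$.
Hence $g_*\nu_y=c\,\nu_{y'}$ if and only if
$$\dim\big\{\zeta\in W_y:\ \rho_y(\zeta,w)\neq c\,\rho_{y'}(g\zeta,gw)\text{ for some }w\in W_y^d\big\}<d.$$
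Dimension is definable in semialgebraic families, so the claim follows.
\end{proof}

The next claim is a linear version of a well-known lemma of Furstenberg~\cite{furstenberg}.

\begin{claim}
\label{compact}
If $\nu_y$ is finite then $K_y$ is compact.
\end{claim}

\begin{proof}[Proof of Claim~\ref{compact}]
Comparing total masses, we see that $K_y$ is the stabiliser of $\nu_y$, and so is a closed subgroup of $\GL(W_y)$.
It suffices to show that it is bounded.
Otherwise there are $g_k\in K_y$ with $\|g_k\|\to\infty$ and $g_k/\|g_k\|\to g\neq0$.
Then $|g_k\zeta|\to\infty$ for all $\zeta\in W_y\setminus\ker g$.
This set has some measure $\epsilon>0$, since the support of $\nu_y$ spans $W_y$.
By Fatou's lemma and the invariance of $\nu_y$, the complement of every ball has measure at least $\epsilon$.
This contradicts finiteness.
\end{proof}

Let $\psi_t$ be the local flow of $u$ on $Y(\RR)$, and $Y_t$ its open domain.
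For $y\in Y_t$ let $g_{t,y}$ be the inverse transpose of the differential of $\psi_t$ at $y$.

\begin{claim}
\label{transport}
Fix $t\in\RR$.
For almost every $x\in N^\circ$ with $y:=\pi(x)\in Y_t$, we have $\phi_t(x)\in N_{\psi_t(y)}$, the map $g_{t,y}$ restricts to an admissible isomorphism $W_y\to W_{\psi_t(y)}$, and $b(\phi_t(x))=g_{t,y}\,b(x)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{transport}]
Let $O_t$ be the open set of $x\in N^\circ$ with $\pi(x)\in Y_t$ and $\phi_t(x)\in N^\circ$.
It has full measure in $N^\circ\cap\pi^{-1}(Y_t)$.
The orbit of $x\in O_t$ may leave $U$ at intermediate times.
However, the affine coordinates of $\pi(\phi_s(x))$ are meromorphic in $s$, and agree with those of $\psi_s(\pi(x))$ for $s$ near $0$.
By analytic continuation, $\pi\circ\phi_t=\psi_t\circ\pi$ on $O_t$.
The same applies to $-t$, so $\phi_t:O_t\to O_{-t}$ is a diffeomorphism lying over $\psi_t$.

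Since $\phi_t$ preserves $\alpha$, we get the formula for $b(\phi_t(x))$.
By Fubini's theorem, for almost every $y\in Y_t$ the sets $O_t$ and $O_{-t}$ have full measure in $N_y$ and $N_{\psi_t(y)}$, respectively.
Since $\phi_t$ preserves $\mu$, for such $y$ it carries $\mu_y$ to $\mu_{\psi_t(y)}$ multiplied by the absolute Jacobian of $\psi_t$ at $y$.
Pushing forward by $b$ gives admissibility.
\end{proof}

We will construct a function and a $1$-form out of the admissible maps, and apply the following remark to both.
Suppose $\theta$ is a semialgebraic function or $1$-form defined almost everywhere on $N^\circ$, and that for each $t$ we have $\phi_t^*\theta=\theta$ almost everywhere over $Y_t$.
There is an open semialgebraic set of full measure on which $\theta$ is Nash, that is, analytic and semialgebraic (see~\cite{bcr}).
By continuity its Lie derivative along $v$ vanishes there.
Germs of Nash functions are algebraic over $\RR(X)$.
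So by Lemma~\ref{rigid}(a), on this open set $\theta$ is locally a constant, or locally a constant multiple of $\alpha$.

First the function.
For $x,x'\in N^\circ$ write $x\sim x'$ if some admissible map $W_{\pi(x)}\to W_{\pi(x')}$ takes $b(x)$ to $b(x')$.
By Claim~\ref{definable} this is a semialgebraic equivalence relation.
By definable choice in the real field, there is a semialgebraic map $h:N^\circ\to\RR^k$ whose nonempty fibres are the equivalence classes.
By Claim~\ref{transport} the remark applies to the coordinates of $h$.
Thus:
\begin{equation}
\label{open}
\text{almost every $x\in N^\circ$ lies in the interior of its equivalence class.}
\end{equation}

Now the $1$-form.
Let $W_y'$ be the space of $K_y$-fixed vectors in $W_y$, and let $W_y''$ be the span of $\{g\zeta-\zeta:g\in K_y,\ \zeta\in W_y\}$.
These spaces depend semialgebraically on $y$.
By Claim~\ref{compact} we have $W_y=W_y'\oplus W_y''$ for almost every $y$.
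Whenever this decomposition holds, let $P_y:W_y\to W_y'$ be the projection, and define
$$\beta_x=\big(P_y\,b(x)\big)\circ d\pi_x\qquad\text{for }x\in N_y.$$
Then $\beta$ is a semialgebraic $1$-form, defined almost everywhere.
An admissible map $W_y\to W_{y'}$ conjugates $K_y$ to $K_{y'}$, and so intertwines $P_y$ and $P_{y'}$.
By Claim~\ref{transport} the remark applies to $\beta$.
Moreover, evaluation at $u(y)$ is a linear functional on $W_y$ that equals $1$ on the support of $\nu_y$, because $\alpha(v)=1$.
It is therefore $K_y$-invariant, and vanishes on $W_y''$.
Hence $\beta(v)=1$, and so $\beta=\alpha$ almost everywhere.
That is:
\begin{equation}
\label{fixed}
\text{for almost every $x\in N^\circ$, the vector $b(x)$ is fixed by $K_{\pi(x)}$.}
\end{equation}

Take $x$ satisfying both~\eqref{open} and~\eqref{fixed}, and let $y=\pi(x)$.
Every $x'\in N_y$ close to $x$ is equivalent to $x$, so $b(x')\in K_y\,b(x)=\{b(x)\}$.
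As $\dim N_y=d>0$, this contradicts~\eqref{immersion}.
\end{proof}

\begin{theorem}
\label{main}
If the nondegenerate closed orbits of a compact algebraic Reeb flow are Zariski dense, then its generic type is minimal and disintegrated.
\end{theorem}

\begin{proof}
Proposition~\ref{nofibrations} and Lemma~\ref{rigid}(a) give the hypotheses of Proposition~\ref{criterion}.
\end{proof}

\section{Consequences for geodesic flows}
\label{geodesic-section}

\noindent
By a {\em compact algebraic Riemannian manifold} we mean a compact connected component $M$ of $V(\RR)$, where $V$ is a smooth geometrically irreducible real variety of dimension $n\geq2$, together with a regular symmetric $2$-tensor $g$ on $V$ that is positive definite on $M$.
Shrinking $V$, we assume that $g$ is nondegenerate everywhere.
Then
$$X=\{w\in TV:g(w,w)=1\}$$
is smooth and geometrically irreducible, being a bundle of irreducible affine quadrics over $V$.
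Identifying $TV$ with $T^*V$ by means of $g$, the tautological form restricts to a contact form $\alpha$ on $X$.
With $N$ the unit tangent bundle of $M$, we obtain a compact algebraic Reeb flow, namely the geodesic flow.
A closed geodesic is nondegenerate exactly when none of its iterates carries a nonzero periodic perpendicular Jacobi field.

Recall that a manifold of nonpositive curvature has {\em rank one} if some geodesic carries no nonzero parallel perpendicular Jacobi field.
Such geodesics are also said to have rank one.

\begin{theorem}
\label{geodesic}
Let $(M,g)$ be a compact algebraic Riemannian manifold.
The generic type of its geodesic flow is minimal and disintegrated in each of the following cases.
\begin{itemize}
\item[(I)]
The sectional curvature is negative, or more generally the geodesic flow is Anosov.
\item[(II)]
The sectional curvature is nonpositive and $M$ has rank one.
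\item[(III)]
$M$ is a surface and the geodesic flow has positive topological entropy.
This holds for every $g$ if $\chi(M)<0$.
\item[(IV)]
$M$ is a surface and all its closed geodesics are nondegenerate.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem~\ref{main} we need only check $(*)$.

In case~(I) the flow is a volume preserving Anosov flow, so its closed orbits are hyperbolic and dense in $N$~\cite{anosov}.

In case~(II) the vectors tangent to rank one geodesics form a nonempty open subset of $N$, in which the periodic vectors are dense~\cite{ballmann,bbe}.
In nonpositive curvature the squared norm of a Jacobi field is convex, and a bounded Jacobi field is parallel.
So closed geodesics of rank one are nondegenerate.

In case~(III) we use Katok's theorem that a smooth flow without zeros on a closed $3$-manifold, of positive topological entropy, has infinitely many hyperbolic closed orbits (\cite{katok}; see~\cite{ly} for flows).
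Then Lemma~\ref{three} applies.
That the entropy is positive when $\chi(M)<0$ is due to Dinaburg~\cite{dinaburg}.

In case~(IV) Lemma~\ref{three} applies again, because every closed Riemannian surface has infinitely many geometrically distinct closed geodesics.
For the sphere, and hence the projective plane, this is the theorem of Bangert and Franks~\cite{bangert,franks}.
For the other surfaces one minimises length in free homotopy classes.
\end{proof}

Here is what this means for the geodesics as functions.
Call a unit speed geodesic $\gamma:\RR\to M$ {\em generic} if the curve $(\gamma,\dot\gamma)$ is Zariski dense in $X$.
In case~(I) almost every geodesic is generic, by ergodicity.
The rational functions of $(\gamma,\dot\gamma)$ form a differential field $\CC\langle\gamma\rangle$ of meromorphic functions on $\RR$.
The fields below are understood to lie in a common differential field extension.

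\begin{corollary}
\label{functions}
Let $(M,g)$ be as in Theorem~\ref{geodesic}, of dimension $n$, and let $\gamma$ be a generic geodesic.
\begin{itemize}
\item[(a)]
Suppose $\CC=L_0\subseteq\dots\subseteq L_r$ are differential fields, and each $L_{i+1}/L_i$ is strongly normal or has transcendence degree less than $2n-1$.
Then no nonconstant element of $\CC\langle\gamma\rangle$ is algebraic over $L_r$.
\item[(b)]
Only countably many geodesics are interalgebraic with $\gamma$ over $\CC$.
If $\gamma_1,\dots,\gamma_r$ are generic geodesics, no two interalgebraic, then
$$\trdeg\big(\CC\langle\gamma_1,\dots,\gamma_r\rangle/\CC\big)=r(2n-1).$$
\end{itemize}
\end{corollary}

\begin{proof}
Let $a=(\gamma,\dot\gamma)$ and $p=\tp(a/\CC)$.
Being minimal and disintegrated, $p$ is orthogonal to $\C$.

(a)
By minimality, each nonconstant element of $\CC\langle\gamma\rangle$ is interalgebraic with $a$.
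So if the statement fails, then $a\in\acl(L_{i+1})\setminus\acl(L_i)$ for some $i$.
Then $a$ is independent from $L_i$ over $\CC$, so $\trdeg(L_{i+1}/L_i)\geq 2n-1$.
The extension is therefore strongly normal, which makes $\tp(a/L_i)$ almost internal to $\C$, a contradiction.

(b)
The second assertion is disintegration.
For the first, let $k\subseteq\CC$ be a countable algebraically closed field over which $X$ and $v$ are defined.
By orthogonality to $\C$, two realisations of $p$ that are independent over $k$ remain so over $\CC$.
So the realisations of $p$ that are interalgebraic with $a$ lie in the countable set $\acl(ka)$.
\end{proof}

\section{An application to generic metrics}
\label{generic-section}

\noindent
Minimality and disintegration are preserved when an automorphism of $\CC$ is applied to the coefficients of an equation.
So if they hold on an open set of real parameters in a family, they hold for all sufficiently generic complex parameters, whatever the real dynamics may be there.
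The simplest instance contrasts with Jacobi's integration of the geodesics on quadrics.

\begin{example}
Let $P(x,y,z)$ be a polynomial of degree $e\geq4$, all $\binom{e+3}{3}$ of whose coefficients are algebraically independent over $\mathbb Q$.
Then the geodesic flow of $dx^2+dy^2+dz^2$ on the surface $P=0$ has minimal and disintegrated generic type.
\end{example}

\begin{proof}
The real surface $(x^2-1)^2+(y^2-1)^2+(z^2-1)^2=3/2$ is compact and nonsingular.
It bounds a thickening of the edges of a cube, so it has genus~$5$.
The zero set of any nearby real polynomial of degree $e$ has a compact component of the same genus.
Among these polynomials is a conjugate of $P$ under an automorphism of $\CC$, and Theorem~\ref{geodesic}(III) applies to it.
\end{proof}

For the general statement, fix a smooth geometrically irreducible real affine variety $V\subseteq\mathbb A^s$ of dimension $n\geq2$, such that $V(\RR)$ has a compact connected component $M$.
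Let $k\subseteq\RR$ be a finitely generated field of definition for $V$.
By a {\em generic metric of degree $e$} we mean the restriction to $V$ of a tensor $\sum_{i\leq j}g_{ij}\,dx_i\,dx_j$, where the $g_{ij}$ are complex polynomials of degree $e$ in which the coefficients of all monomials of degree at most $e$ are jointly algebraically independent over $k$.
Its geodesic vector field is defined over the open subset of $V$ where it is nondegenerate.

\begin{theorem}
\label{generic}
For all sufficiently large $e$, the geodesic flow of every generic metric of degree $e$ on $V$ has minimal and disintegrated generic type.
In particular, the algebraic metrics with this property are $C^\infty$-dense among the Riemannian metrics on $M$.
\end{theorem}

We need an open set of metrics on $M$ in which $(*)$ holds.
For $n\geq3$ we get one by transplanting most of the geodesic flow of a hyperbolic manifold into a ball.
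Let $H$ be a closed orientable $n$-manifold of curvature $-1$; these exist for all $n\geq2$ by~\cite{borel}.
Let $\Sigma\subset H$ be the image of the closed codimension two faces of a Dirichlet polyhedron.
The following is proved by a Cantor set construction of the kind familiar from work on nondense orbits, such as~\cite{urbanski}.

\begin{lemma}
\label{avoid}
The geodesic flow of $H$ has a compact invariant set $\Lambda$, of topological entropy greater than $n-\frac54$, whose projection to $H$ is disjoint from $\Sigma$.
\end{lemma}

\begin{proof}
In the upper half-space, consider the rays $\gamma_\xi(t)=(\xi,\exp(-t))$, $t\geq0$, for $\xi\in[0,1]^{n-1}$.
Fix a large integer $q$ and put $T=\log q$.
The cubes of {\em level $j$} are those in the subdivision of $[0,1]^{n-1}$ into cubes of side $q^{-j}$.
Below, $C$ denotes constants that depend only on $H$ and the polyhedron.

Keep all cubes of level $1$.
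Suppose a cube $Q$ of level $j\geq 1$ has been kept.
The points $\gamma_\xi(t)$ with $\xi\in Q$ and $(j-1)T\leq t\leq jT$ lie within distance $C$ of a geodesic segment of length $T$.
So at most $CT$ of the lifted faces of $\Sigma$ come within distance $1$ of them.
Each such face is totally geodesic of codimension two, so it lies in a vertical hyperplane.
Discard the subcubes of $Q$ of level $j+1$ that come within Euclidean distance $q^{-j-1}$ of one of these hyperplanes.
At most $CTq^{n-2}$ are discarded, so for large $q$ at least $q^{n-1}/2$ are kept.

If $\xi$ lies in a kept cube of every level, then $\gamma_\xi$ stays at distance at least $\epsilon=\operatorname{arsinh}(q^{-2})$ from the lift of $\Sigma$.
Let $\Lambda^+$ be the compact set of unit vectors of $H$ whose forward geodesics stay at distance at least $\epsilon$ from $\Sigma$.
Fix a positive $\delta<\frac12$ below the injectivity radius.
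By the pigeonhole principle there are at least $c\,(q^{n-1}/2)^j$ such points $\xi$, with mutual distances between $q^{-j}$ and $\delta$, where $c>0$ is independent of $j$.
Any two of the corresponding rays are at distance exactly $\delta$ at some time in $[0,jT]$, and then so are their images in $H$.
So the entropy on $\Lambda^+$ is at least $n-1-\log2/\log q$.
The invariant set $\Lambda=\bigcap_{t\geq0}\phi_t(\Lambda^+)$ carries the same invariant measures, and so has the same entropy.
Now take $q$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}]
We show that there is a nonempty $C^2$-open set $\mathcal O$ of smooth metrics on $M$, all of whose algebraic members satisfy $(*)$.
This suffices.
Indeed, by Weierstrass approximation $\mathcal O$ contains a metric with polynomial coefficients, and hence a real generic metric of every sufficiently large degree $e$.
Theorem~\ref{main} applies to that metric, and any two generic metrics of degree $e$ are conjugate under an automorphism of $\CC$ over $k$.
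The density statement follows by Weierstrass approximation again.

We use the structural stability of hyperbolic sets and the Anosov closing lemma, for which see~\cite{fh}.
If $n=2$, embed a hyperbolic pair of pants with geodesic boundary, together with collars, in a disc in $M$, and extend the metric to $M$.
The geodesics that stay in the pair of pants form a hyperbolic set with infinitely many closed orbits.
This persists for nearby metrics, and Lemma~\ref{three} gives $(*)$.

Suppose $n\geq3$.
The manifold $H\setminus\Sigma$ is the interior of a ball with $1$-handles attached, one for each pair of facets of the polyhedron.
Being orientable, it embeds in $\RR^n$, and so in $M$.
Choose a smooth metric $g_0$ on $M$ that agrees with the hyperbolic one near the projection of the set $\Lambda$ of Lemma~\ref{avoid}.
Then $\Lambda$ is a hyperbolic set for $g_0$, and near $\Lambda$ we have $\log\|d\phi_{\pm1}\|=1$ in the Sasaki metric.
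Fix $\lambda>1$ with $\lambda(n-\frac32)<n-\frac54$.
For $g$ sufficiently $C^2$-close to $g_0$, there is a nearby hyperbolic set $\Lambda_g$, orbit equivalent to $\Lambda$ with a time change close to $1$.
So for $g$ in a small enough neighbourhood $\mathcal O$ of $g_0$, the entropy of $\Lambda_g$ exceeds $n-\frac54$, and $\log\|d\phi_{\pm1}\|\leq\lambda$ near $\Lambda_g$.

Let $g\in\mathcal O$ be algebraic, and let $Z$ be the Zariski closure of its nondegenerate closed orbits.
By the closing lemma, every recurrent point of $\Lambda_g$ is a limit of hyperbolic periodic points.
So $Z$ contains the closure $R$ of these recurrent points, and $R$ has the same entropy as $\Lambda_g$.
Suppose $Z\neq X$.
Then $Z\cap N$ is an invariant semialgebraic set of dimension at most $2n-2$, and it meets each semialgebraic disc transverse to the flow in dimension at most $2n-3$.
A bounded semialgebraic set of that dimension is covered by $O(r^{-(2n-3)})$ balls of radius $r$.
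For small $\delta$, two points of $R$ at distance at most $\delta\exp(-\lambda t)$ stay $O(\delta)$-close during the time interval $[-t,t]$.
Covering $R$ by finitely many flow boxes, we obtain an $O(\delta)$-spanning set for this interval of size $O_\delta\big(\exp(\lambda(2n-3)t)\big)$.
The entropy of $R$ is therefore at most $\lambda(n-\frac32)<n-\frac54$.
This contradiction shows that $Z=X$.
\end{proof}

\end{document}
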